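# Massive Skyrmions and Hopfions exist in every topological class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Skyrme and Faddeev energies on $\mathbb R^3$, with the standard mass term of any positive strength, attain their infimum in every topological class. Without the mass term we prove existence in charge two for both models, and for infinitely many charges in the Skyrme model. With or without mass, every minimizer is real analytic outside a compact set of measure zero and has a nonzero far field.

## 1. Introduction

Let $n\in\{2,3\}$, $N=(0,\dots,0,1)\in S^n$ and $m\ge0$. For a matrix $\xi$, let $\Lambda^2\xi$ be the list of its $2\times2$ minors, and put $f(\xi)=|\xi|^2+|\Lambda^2\xi|^2$. We consider
$$E(u)=\int_{\mathbb R^3}f(\nabla u)+m^2|u-N|^2$$
on the class
$$\mathcal X=\{u\in W^{1,2}_{\rm loc}(\mathbb R^3;S^n):\ u-N\in L^6,\ E(u)<\infty\}.$$
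This is Skyrme's energy for $n=3$, where $m$ is the pion mass, and Faddeev's energy for $n=2$. Other positive coupling constants reduce to these by scaling.

The charge is the degree or the Hopf invariant:
$$Q(u)=\frac1{2\pi^2}\int u^*\mathrm{vol}_{S^3}\quad(n=3),\qquad Q(u)=\frac1{16\pi^2}\int \mathbf B\cdot\operatorname{curl}(-\Delta)^{-1}\mathbf B\quad(n=2).$$
Here $\mathbf B$ is the vector field dual to $u^*\mathrm{vol}_{S^2}$. We use the known fact that $Q(u)\in\mathbb Z$ for every $u\in\mathcal X$. This is proved in [EM] for $n=3$, and in [AK2], completing an argument of [LY1], for $n=2$. Set
$$I_q=\inf\{E(u):u\in\mathcal X,\ Q(u)=q\}.$$
A *minimizer* is a map $u\in\mathcal X$ with $E(u)=I_{Q(u)}$. The two basic questions are whether each $I_q$ is attained and whether minimizers are regular.

### Previous results

Auckly and Kapitanski [AK1] found Faddeev minimizers in every homotopy class on a closed three-manifold, and conjectured that they are smooth. On $S^3$, the Hopf map is now known to be the minimizer in its class throughout its stability range [GLZ, WZ].

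On $\mathbb R^3$ a minimizing sequence may split into lumps that drift apart. For $m=0$ the following was known.

- In the Skyrme model $I_{\pm1}$ is attained. Existence in higher degree was conditional on the binding inequalities $I_{p+q}<I_p+I_q$ (Esteban [Es]; see also [EM, LY1]).
- In the Faddeev model $I_q$ is attained for $q=\pm1$ and for an unspecified infinite set of $q$ (Lin and Yang [LY1, LY2]). See [BM] for a recent account.
- Manton, Schroers and Singer [MSS], developing an idea of Castillejo and Kugler, showed that two distant Skyrme solitons can be made to attract if their leading multipole orders differ by at most two. They assume decay and Hölder continuity of the gradient, and point out that these are not known for minimizers.

To our knowledge, existence was not known for any specified charge with $|q|\ge2$, in either model, for any $m\ge0$. Nor do we know of any regularity theorem for these minimizers. The partial regularity theory for polyconvex integrals in [FH, EMi] requires, in dimension three, control of $\nabla u$ in $L^p$ with $p>2$. See [CP] for related model problems.

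### New results

All three theorems hold for both $n=2$ and $n=3$.

**Theorem A.** *Let $m>0$. Then $I_q$ is attained for every $q\in\mathbb Z$, and*
$$I_{p+q}<I_p+I_q\qquad\text{for all }p,q\ne0 .$$
*For $q\neq0$, every minimizing sequence has a subsequence that converges strongly in $W^{1,2}$, after translations, to a minimizer.*

**Theorem B.** *Let $m=0$. Then $I_{\pm2}$ is attained, and $I_{2q}<2I_q$ for all $q\ne0$. Every $q\neq 0$ is a finite sum of pairwise distinct nonzero integers $q_j$ such that each $I_{q_j}$ is attained and $I_q=\sum I_{q_j}$. In particular, infinitely many $I_q$ are attained.*

**Theorem C.** *Let $m\ge0$. Every minimizer is real analytic outside a compact set of Lebesgue measure zero. A nonconstant minimizer has a nonzero far field, in the sense of Propositions 8.1 and 8.2.*

We do not prove existence for all charges when $m=0$, and we do not prove that the singular set is empty.

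The main tool is an extension lemma on $S^2$ that does not increase Jacobians (§3). It yields an oscillation bound for minimizers (§5), and then partial regularity (§6). The singular set might disconnect $\mathbb R^3$, so a separate argument is needed to show that a minimizer cannot be constant near infinity (§7). Its tail is therefore nontrivial (§8), and suitably rotated tails attract (§9).

## 2. Preliminaries

Write $\Lambda^2(\xi+\zeta)=\Lambda^2\xi+\xi\diamond\zeta+\Lambda^2\zeta$, with $\diamond$ bilinear. Composition with an $L$-Lipschitz map multiplies the singular values of a gradient by at most $L$. We write $\Pi$ for radial projection onto the target sphere.

The $2\times2$ minors of the gradient are null Lagrangians on $W^{1,2}$, and they converge as distributions under weak $W^{1,2}$ convergence. Suppose $u_k\to u$ in $L^2_{\rm loc}$ with bounded energy. Then $\nabla u_k$ and $\Lambda^2\nabla u_k$ converge weakly in $L^2$, so $E$ is lower semicontinuous. The $3\times3$ minors $d(u_k^a\,du_k^b\wedge du_k^c)$ are bounded by $|\Lambda^2\nabla u_k|^{3/2}$ and converge weakly in $L^{4/3}$.

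For $n=3$ we have $6|u^*\mathrm{vol}|\le f(\nabla u)$. For $n=2$ we have $|\mathbf B|=|\Lambda^2\nabla u|\le\frac12|\nabla u|^2$, so $|\mathbf B|^{3/2}\le f(\nabla u)$. By the Hardy–Littlewood–Sobolev inequality, $Q$ is then a bounded quadratic form in $\mathbf B\in L^{3/2}$. Since $Q$ is an integer, we obtain $\inf_{q\ne0}I_q>0$ and the following lemma.

**Lemma 2.1.** *For each $u\in\mathcal X$ there is $\varepsilon_*>0$ with this property. If $v\in\mathcal X$ equals $u$ outside a set $D$ and $\int_D f(\nabla u)+f(\nabla v)\le\varepsilon_*$, then $Q(v)=Q(u)$.*

Put $\mathcal A(\xi)=\frac12Df(\xi)-\xi$. Then $|\mathcal A(\xi)|\le C|\xi||\Lambda^2\xi|$, and $|\mathcal A(\xi):T\xi|\le C|T||\Lambda^2\xi|^2$ for square matrices $T$.

Let $u$ be a minimizer, and let $X(x,y)\in T_yS^n$ be smooth and compactly supported in $x$. The charge of $\Pi(u+tX(x,u))$ is continuous in $t$, hence constant. The $t$-derivative of its energy density is bounded by $C(1+f(\nabla u))$. Therefore
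$$\int(\nabla u+\mathcal A(\nabla u)):\nabla[X(x,u)]-m^2N\cdot X(x,u)=0.\tag{2.1}$$
In particular,
$$-\operatorname{div}(\nabla u+\mathcal A(\nabla u))=(|\nabla u|^2+2|\Lambda^2\nabla u|^2)u+m^2(N-(N\cdot u)u).\tag{2.2}$$

We also use the standard iteration lemma [Gi, Ch. V]. If $Z\geq0$ is bounded, $\kappa<1$, and $Z(s)\le\kappa Z(t)+A(t-s)^{-\gamma}+A'$ for all $s_0\le s<t\le t_0$, then $Z(s_0)\le C_{\kappa,\gamma}(A(t_0-s_0)^{-\gamma}+A')$.

## 3. Removing spikes without increasing Jacobians

A map with small Dirichlet energy on $S^2$ can have tall thin spikes. The next lemma retracts them at a cost smaller than any power of their energy. It plays the role of Luckhaus's lemma [Lu]. The construction is suggested by the fact that rank-one Lipschitz maps of $S^2$ factor through trees [WY]. In this section $\nabla$ is the gradient on $S^2$.

**Lemma 3.1.** *For each $p\ge1$ there are $\tau_0,C_p>0$ such that the following holds. Let $w\in W^{1,2}(S^2;\mathbb R^{n+1})$ take values in a compact set $\Sigma$, with $\sigma:=1+\int_{S^2}f(\nabla w)<\infty$. Suppose that $k\ge0$, $\delta>0$, $0<\tau\le\tau_0$ and*
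$$\|(|w|-k)_+\|_{W^{1,2}}\le\tau\delta .$$
*Put $\lambda=C_p\tau^p\sigma$. Then there is $U\in W^{1,2}(S^2\times(0,1);\mathbb R^{n+1})$ with $U(\cdot,0)=w$ and:*

(a) *$|\nabla U|\le|\nabla w|$ and $|\Lambda^2\nabla U|\le|\Lambda^2\nabla w|$ a.e., and likewise for $U(\cdot,1)$;*

(b) *$\iint|\partial_sU|^2+|\partial_sU\wedge\nabla U|^2\le\lambda^2$;*

(c) *$\operatorname{dist}(U,\Sigma)\le\lambda$;*

(d) *$|U(\cdot,1)|\le k+2\delta+\lambda$.*

*Proof.* In Steps 1–4 we assume that $w$ is smooth and that its components $w^a$ are Morse functions. In these steps we ignore $\Sigma$ and allow $2\tau$ in place of $\tau$ in the hypothesis.

**Step 1: a connected base set.** Let $\varphi=(|w|-k)_+/\delta$. Sobolev's inequality gives $|\{\varphi>1\}|\le C\tau^{4p}$. By the coarea formula, some regular level $\{\varphi=t\}$ with $1<t<2$ has length at most $\int_{\varphi>1}|\nabla\varphi|\le C\tau^{2p}$.

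Each component of this level bounds a small open disc, of area at most a constant times its squared length. These discs are nested or have disjoint closures. Let $\Omega$ be their union and $G=S^2\setminus\Omega$. The interior of $G$ is connected, avoids $\{\varphi=t\}$, and has larger area than $\{\varphi>1\}$. Hence
$$|\Omega|\le C\tau^{4p}\le1,\qquad |w|\le k+2\delta\ \text{ on }G.\tag{3.1}$$
If $\Omega$ is empty, take $U=w$. Otherwise fix $x_0\in G$ that is not a critical point of any $w^a$.

**Step 2: layers.** Consider the metric $g=\sum_a(dw^a)^2+\epsilon^2g_{S^2}$. Let $\alpha$ be its area measure and $A=\alpha(\Omega)$. As $\epsilon\to0$, we have $A\to\int_\Omega|\Lambda^2\nabla w|$. Let $d$ be the $g$-distance to $G$. Its positive level sets have measure zero.

Fix a small $\eta>0$ and put $h_0=0$. By the intermediate value theorem we can choose successively $\ell_i\ge\eta$ such that, with $h_i=h_{i-1}+\ell_i$ and $L_i=\{h_{i-1}<d\le h_i\}$,
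$$\ell_i^2=\alpha(L_i)+\eta\ell_i .$$
Stop at the first index $J$ with $h_J\ge\max d$. Since $\ell_i\le A^{1/2}+\eta$, for small $\eta$ we have
$$\alpha(L_i)\le\ell_i^2,\qquad\sum_i\ell_i^2\le2A.\tag{3.2}$$
Put $L_0=G$, and $\ell_i=0$ for $i\notin\{1,\dots,J\}$.

**Step 3: erasing level circles.** Fix $a$. A *circle* will mean a connected component of a regular level set of $w^a$. For a family $\mathcal S$ of circles define
$$\mu(\mathcal S)=\int_{\mathbb R}\#\{\Gamma\in\mathcal S:\ w^a|_\Gamma=c\}\,dc .$$
Let $\mathbf 1_{\mathcal S}$ be the indicator of their union, assumed Borel. Near a noncritical point it is a function of $w^a$. So the bounded form $\mathbf 1_{\mathcal S}\,dw^a$ is closed off a finite set, and hence on all of $S^2$. It therefore equals $dV$ for a Lipschitz function $V$ with $V(x_0)=0$.

Integrate $dV$ along a smooth path from $x_0$ to $x$ avoiding critical points, and apply the one-dimensional area formula. By the Jordan curve theorem, the signed number of crossings of a circle is $\pm1$ if it separates $x$ from $x_0$, and $0$ otherwise. Thus
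$$|V(x)|\le\mu\{\Gamma\in\mathcal S:\ \Gamma\text{ separates }x\text{ from }x_0\}.\tag{3.3}$$

For $1\le i\le J$, define $U_i^a$ by $U_i^a(x_0)=w^a(x_0)$ and $dU_i^a=\mathbf 1_{\{\Gamma:\,\max_\Gamma d\le h_i\}}\,dw^a$. Then $U_J=w$, and $U_i$ is locally constant on $\{d>h_i\}$. For $i\ge2$ put $\Delta_i=U_i-U_{i-1}$. The function $\Delta^a_i$ corresponds to the family
$$\mathcal S_i=\{\Gamma:\ h_{i-1}<\max_\Gamma d\le h_i\}.$$

Let $\mathcal C_i$ be the family of circles with $\min_\Gamma d\le h_{i-1}$ and $\max_\Gamma d\ge h_i$. Each of them has $g$-length at least $\ell_i$ inside $L_i$. Since $w^a$ is $1$-Lipschitz for $g$, the coarea formula gives
$$\mu(\mathcal C_i)\le\alpha(L_i)/\ell_i\le\ell_i .$$

Join $x_0$ to $x$ by a path in $G$ followed by a shortest $g$-geodesic from $G$ to $x$. Along that geodesic, $d$ is arclength. Every circle separating $x$ from $x_0$ meets this path. We draw two conclusions from (3.3).

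- A separating circle in $\mathcal S_i$ either belongs to $\mathcal C_{i-1}$, or meets the part of the geodesic where $h_{i-2}<d\le h_i$. The variation of $w^a$ on that part is at most $\ell_{i-1}+\ell_i$. Hence $|\Delta_i^a|\le2\ell_{i-1}+\ell_i$ everywhere.
- If $x\in L_j$ and $i\ge j+2$, a separating circle in $\mathcal S_i$ belongs to $\mathcal C_{j+1}$. Hence $|\Delta_i^a(x)|\le\mu(\mathcal S_i\cap\mathcal C_{j+1})$. These bounds sum over $i$ to at most $\ell_{j+1}$.

With $\ell_j^*=\ell_{j-1}+\ell_j+\ell_{j+1}$, we obtain
$$\|\Delta_i\|_\infty\le C(\ell_{i-1}+\ell_i),\qquad\sum_{i\ge\max(j,2)}\ \sup_{L_j}|\Delta_i|\le C\ell_j^* .\tag{3.4}$$

**Step 4: the homotopy.** Define $b_i\ge0$ and $s_j$ by
$$b_i^2=\int|\Delta_i|^2\big(1+\mathbf 1_{\{d\le h_i\}}|\nabla w|^2\big),\qquad s_j=\int_{L_j}1+|\nabla w|^2 .$$
By (3.4),
$$\sum_ib_i\le C\sum_j\ell_j^*s_j^{1/2}+C\sum_{i\geq2}(\ell_{i-1}+\ell_i)\,|\{d>h_i\}|^{1/2}.$$
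The last sum is at most $2\int_0^\infty|\{d>h\}|^{1/2}dh$. By the isoperimetric inequality and the coarea formula, this is at most $C\int_\Omega|\nabla d|$. Using $|\nabla d|\le|\nabla w|+\epsilon$ and (3.2), we get
$$\Big(\sum_ib_i\Big)^2\le C(A+|\Omega|)\int_{S^2}1+|\nabla w|^2 .\tag{3.5}$$

Let $U$ interpolate linearly through $U_J,U_{J-1},\dots,U_1$, spending time $b_i/\sum b_j$ between $U_i$ and $U_{i-1}$. During that time $\nabla U=0$ on $\{d>h_i\}$. Therefore
$$\nabla U^a=\theta^a\nabla w^a\ \text{ with }0\le\theta^a\le1,\qquad\iint|\partial_sU|^2(1+|\nabla U|^2)\le\Big(\sum b_i\Big)^2.\tag{3.6}$$

By (3.4) and (3.2), $|U_i-w|\le CA^{1/2}$ on $\{d\le h_i\}$. Following geodesics back towards $G$ shows that $U_i$ takes all its values on this set. Hence
$$\operatorname{dist}(U,w(S^2))\le CA^{1/2},\qquad|U_1|\le k+2\delta+CA^{1/2}.\tag{3.7}$$
The second bound also uses (3.1) and $h_1\le(2A)^{1/2}$.

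**Step 5: general $w$.** Mollify and perturb to obtain smooth maps $w_j\to w$ in $W^{1,2}$ with Morse components. Poincaré's inequality in dimension two gives $\sup\operatorname{dist}(w_j,\Sigma)\to0$. Also $\Lambda^2\nabla w_j\to\Lambda^2\nabla w$ in $L^1$. For large $j$ and small $\epsilon_j$ we therefore have
$$A_j\le|\Omega_j|^{1/2}\|\Lambda^2\nabla w\|_2+o(1)\le C\tau^{2p}\sigma^{1/2}.$$

By (3.5) and (3.6), the homotopies have a weak $W^{1,2}$ subsequential limit $U$. Since $\nabla w_j$ converges strongly, the identity $\nabla U^a=\theta^a\nabla w^a$ with $0\le\theta^a\le1$ persists, also at $s=1$. Each tangential minor of $U$ is thus $\theta^a\theta^b$ times the corresponding minor of $w$. This is (a). Property (b) follows from (3.5), (3.6) and weak continuity of minors. Properties (c) and (d) follow from (3.7). ∎

## 4. Splitting of minimizing sequences

For $m=0$, decompositions like the one in this section go back to [Es, LY1]. We give a proof for all $m\ge0$, using concentration compactness [Li].

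**Lemma 4.1.** *For $u\in\mathcal X$ there are maps $u_k\in\mathcal X$, each equal to $N$ outside a ball, with $Q(u_k)=Q(u)$ and $E(u_k)\to E(u)$.*

*Proof.* By Hardy's inequality, $|u-N|^2/|x|^2$ is integrable. So along a sequence $R\to\infty$, the maps $w(y)=u(Ry)-N$ on $S^2$ satisfy
$$R\|w\|_{W^{1,2}}^2+R^{-1}\|\Lambda^2\nabla w\|_2^2+m^2R^3\|w\|_2^2\to0 .$$
Apply Lemma 3.1 with $\Sigma=S^n-N$, $k=0$, $\delta=1/8$, $\tau=R^{-1/2}$ and $p=10$. Then $\lambda=O(R^{-4})$. Extend $U$ by $U(\cdot,s)=(2-s)_+U(\cdot,1)$ for $s\ge1$.

Replace $u$ outside $B_R$ by $\Pi(N+U(x/|x|,|x|/R-1))$. The new energy outside $B_R$ is at most
$$C\iint R(|\nabla U|^2+|\partial_sU|^2)+R^{-1}(|\Lambda^2\nabla U|^2+|\partial_sU\wedge\nabla U|^2)+m^2R^3|U|^2 .$$
This tends to zero by (a), (b) and (d). Lemma 2.1 shows that the charge is eventually unchanged. ∎

For a sequence $u_k$ of bounded energy, put $\mu_k=(f(\nabla u_k)+|u_k-N|^6)\,dx$. A *system of centres* is an at most countable family of sequences $(x_k^j)_k$ such that $|x^i_k-x_k^j|\to\infty$ for $i\ne j$, and
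$$\lim_{J\to\infty}\lim_{R\to\infty}\limsup_{k\to\infty}\ \sup\Big\{\mu_k(B_1(x)):x\notin\bigcup_{j\le J}B_R(x_k^j)\Big\}=0.\tag{4.1}$$

Such a system exists along a subsequence. Choose each new sequence diverging from the previous ones, with $\lim_k\mu_k(B_1(x_k^j))$ at least half the supremum of the possible values, and diagonalize. These limits are summable in $j$, which gives (4.1).

Along a further subsequence, $u_k(x_k^j+\cdot)\to u^j\in\mathcal X$ in $L^2_{\rm loc}$ for every $j$.

**Lemma 4.2.** *We have $\sum_jE(u^j)\le\liminf E(u_k)$, and $Q(u_k)=\sum_jQ(u^j)$ for large $k$.*

*Proof.* The first claim is lower semicontinuity. It implies that only finitely many $Q(u^j)$ are nonzero.

Let $n=3$. For a smooth $2$-form $\gamma$ on $S^3$, we have $u^*\gamma\in L^1$ and $d(u^*\gamma)=u^*d\gamma$. The latter holds because the forms $du^a\wedge du^b$ are closed and in $L^2$. Hence $\int u^*d\gamma=0$. It follows that $Q(u)=\int u^*\beta$, where $\beta$ is a $3$-form of integral one supported in $\{|y-N|>1\}$.

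On a unit ball $B$ with $\mu_k(B)$ small, the Sobolev–Poincaré inequality gives $|B\cap\{|u_k-N|>1\}|\le C\mu_k(B)^3$. By Hölder's inequality, $\int_B|u_k^*\beta|\le C\mu_k(B)^{3/2}$. So by (4.1) the region away from the centres contributes nothing in the limit. On the balls $B_R(x_k^j)$ we use weak continuity.

Let $n=2$. Cut off the kernel of $\operatorname{curl}(-\Delta)^{-1}$ to a smooth kernel $K_s$ that is supported in $\{s\le|x|\le2/s\}$ and unchanged on $\{2s\le|x|\le1/s\}$. This changes $Q$ by at most $Cs\|\mathbf B\|_2^2+Cs^2\|\mathbf B\|_1^2$. These errors are $O(s)$ uniformly for the $u_k$, and also in total for the $u^j$.

The density $\mathbf B_k\cdot(K_s*\mathbf B_k)$ converges weakly near each centre. At $x$ it is bounded by $C_sf(\nabla u_k(x))\,\mu_k(B_{2/s}(x))$. Use (4.1) as before, and then let $s\to0$. ∎

Place the maps of Lemma 4.1 far apart and apply Lemma 4.2. This gives
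$$I_{p+q}\le I_p+I_q .\tag{4.2}$$

**Proposition 4.3.** *Each $q\ne0$ is a finite sum of nonzero integers $q_1,\dots,q_J$ such that every $I_{q_j}$ is attained and $I_q=\sum_jI_{q_j}$.*

*Proof.* Apply Lemma 4.2 to a minimizing sequence, and keep the profiles $u^j$ with charge $q_j\neq0$. By (4.2),
$$I_q\ge\sum E(u^j)\ge\sum I_{q_j}\ge I_q .$$
So equality holds throughout. ∎

## 5. An oscillation bound

In §§5–8, $u$ is a fixed minimizer, and constants may depend on $u$ and $m$.

**Proposition 5.1.** *For every ball $B_r(x_0)$ with $r\le1$,*
$$\operatorname*{ess\,osc}_{B_{r/2}(x_0)}u\le Cr\Big(1+r^{-3}\int_{B_r(x_0)}f(\nabla u)\Big)^{2/3}.$$

In §7 it will matter that the exponent is less than one.

*Proof.* Let $\mathcal E$ be the expression in parentheses, and let $K=K_0\mathcal E^{2/3}$ with $K_0$ large. If $Kr>1/8$ there is nothing to prove, so assume $Kr\le1/8$.

Let $c_0\in S^n$ be a point nearest to the mean of $u$ on $B_r(x_0)$, and put $v(x)=(u(x_0+rx)-c_0)/r$. Then $v$ takes values in a sphere $\Sigma$ of radius $1/r$ through the origin, and $\int_{B_1}f(\nabla v)+|v|^2\le C\mathcal E$.

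We use De Giorgi's iteration. Set
$$k_j=(2-2^{-j})K,\qquad r_j=\tfrac12(1+2^{-j}),\qquad Y_j=K^{-2}\int_{B_{r_j}\cap\{|v|>k_j\}}f(\nabla v)+|v|^2 .$$
Since $\mathcal E\le K^{3/2}$, we have $Y_0\le y_0:=C_1K^{-1/2}$. We claim that $Y_j\le y_j:=b^{-j}y_0$ for all $j$, if $b$ and then $K_0$ are chosen large. The claim gives $|v|\le2K$ on $B_{1/2}$, as required. The constants below do not depend on $j$, $b$ or $K_0$.

Assume $Y_j\le y_j$, and put $\delta=(k_{j+1}-k_j)/5$. Sobolev's inequality for $(|v|-k_j)_+$ gives
$$\int_{B_{r_j}\cap\{|v|>k_j+\delta\}}\big(1+K^{-2}|v|^2\big)\le C^{j+1}y_j^3.\tag{5.1}$$

*A good sphere.* Choose $t\in(r_{j+1},r_j)$ so that the trace $w=v(t\,\cdot)$ on $S^2$ satisfies
$$\sigma\le C2^j\mathcal E,\qquad\|(|w|-k_j)_+\|_{W^{1,2}}^2\le C2^jK^2y_j .$$
Apply Lemma 3.1 at level $k_j$, with $\tau=C^{j+1}y_j^{1/2}$ and $p=16$. Since $\mathcal E^2\le K^3\le Cy_j^{-6}$,
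$$\lambda(\sigma+\mathcal E)\le C^{j+1}y_j^2.\tag{5.2}$$
For large $b$ and $K_0$ we have $\tau\le\tau_0$, $\lambda\le\min(\delta,1/8)$ and $\lambda(\sigma+\mathcal E)\le1$, for every $j$. In particular, $|\Pi U(\cdot,1)|\le k:=k_j+4\delta$.

*A contraction of the target.* Let $\vartheta$ be the polar angle on $\Sigma$, measured from the point $0\in\Sigma$. The cap $\{|y|\le k\}$ is $\{\vartheta\le\kappa\}$ for some $\kappa<1/3$. Let $P:\Sigma\to\Sigma$ preserve meridians and replace $\vartheta$ by $\min\{\vartheta,(3\kappa-\vartheta)_+/2\}$.

The map $P$ is $1$-Lipschitz and fixes the cap. For $\kappa<\vartheta<3\kappa$ its singular values are at most $\max(1/2,\sin\kappa/\sin\vartheta)$, and for $\vartheta>3\kappa$ they vanish. So on $\{|y|>k_{j+1}\}$ its local Lipschitz constant is at most $1-c2^{-j}$.

*The competitor.* With $\hat x=x/|x|$, define
$$\tilde v(x)=\begin{cases}\Pi U(\hat x,(t-|x|)/\lambda),&t-\lambda<|x|<t,\\ P\Pi U(\hat x,(|x|-t+2\lambda)/\lambda),&t-2\lambda<|x|<t-\lambda,\\ Pv\big(tx/(t-2\lambda)\big),&|x|<t-2\lambda .\end{cases}$$
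The traces match, and $\tilde v=v$ on $\partial B_t$. By (a)–(c),
$$\int_{B_t}f(\nabla\tilde v)\le\int_{B_t}f(\nabla(Pv))+C\lambda(\sigma+\mathcal E).$$
The potential density is bounded by $4m^2$. So the rescaled potential energy increases by at most $C\lambda+C|B_t\cap\{|v|>k\}|$.

In the original variables, the $f$-energies of both maps on the ball are at most $Cr^3\mathcal E\le CK^{-3/2}$. For large $K_0$, Lemma 2.1 shows that the competitor has the same charge as $u$. Minimality gives
$$c2^{-j}\int_{B_t\cap\{|v|>k_{j+1}\}}f(\nabla v)\le C\lambda(\sigma+\mathcal E)+C|B_t\cap\{|v|>k\}| .$$
With (5.1) and (5.2), this yields $Y_{j+1}\le C_2^{j+1}y_j^2$. That is at most $y_{j+1}$ if $b\ge C_2$ and $C_2by_0\le1$. ∎

## 6. Partial regularity

We use the blow-up method of [Ev]. For a matrix $F$ put
$$\Phi(x,r,F)=r^{1/2}+r^{-3}\int_{B_r(x)}f(\nabla u-F).$$

**Proposition 6.1.** *For every $M$ there is $\varepsilon>0$ such that, if $|F|\le M$ and $\Phi(x,r,F)\le\varepsilon$, then $u$ is real analytic in $B_{r/2}(x)$. Its derivatives on $B_{r/4}(x)$ then satisfy bounds independent of $x$.*

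*Proof.* **Step 1: almost minimality.** Set $g_F(\xi)=|\xi|^2+|F\diamond\xi+\Lambda^2\xi|^2$. For bounded $F$, the function $g_F$ is comparable to $f$. Moreover $f(F+\xi)-g_F(\xi)$ is a null Lagrangian.

Let $w(y)=r^{-1}u(x+ry)-Fy-a$, where $a$ is any constant vector. Suppose $r$ is small and $\int_{B_1}f(\nabla w)\le1$. We claim that
$$\int_{B_1}g_F(\nabla w)\le\int_{B_1}g_F(\nabla w+\nabla\varphi)+Cr\qquad\text{for }\varphi\in W_0^{1,2}(B_1),\ |\varphi|\le1.\tag{6.1}$$
We may assume that the right-hand integral is smaller than the left-hand one, and so is bounded. Compare $u$ with $\Pi(u+r\varphi((\cdot-x)/r))$, which has the same charge by Lemma 2.1. The projection multiplies singular values by at most $(1-r)^{-1}$. The potential density changes by $O(r)$. This proves (6.1).

Suppose also that $|w|\le1$ on $B_{2\theta}$. For $\theta\le s<t\le2\theta$, take $w+\varphi=\zeta w$, where $\zeta$ is a cutoff with $\zeta=0$ on $B_s$ and $\zeta=1$ off $B_t$. Since $w\otimes\nabla\zeta$ has rank at most one,
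$$\int_{B_s}f(\nabla w)\le C\int_{B_t\setminus B_s}f(\nabla w)+\frac{C}{(t-s)^2}\int_{B_{2\theta}}|w|^2(1+|\nabla w|^2)+Cr .$$
Hole filling and the iteration lemma give
$$\int_{B_\theta}f(\nabla w)\le C\theta^{-2}\int_{B_{2\theta}}|w|^2(1+|\nabla w|^2)+Cr.\tag{6.2}$$

**Step 2: decay.** We show that there are $\theta\in(0,1/4)$ and $\varepsilon>0$ with the following property. If $|F|\le M$ and $\Phi(x,r,F)\le\varepsilon$, then $\Phi(x,\theta r,F')\le\frac12\Phi(x,r,F)$ for some $F'$.

Fix $\theta$, and suppose this fails along a sequence with $\varepsilon_j^2=\Phi(x_j,r_j,F_j)\to0$ and $F_j\to F$. Take the corresponding maps $w_j$ with mean zero. We may assume that $w_j/\varepsilon_j\rightharpoonup w$ in $W^{1,2}(B_1)$. Note that $r_j\le\varepsilon_j^4$.

We first show that
$$\sup_{B_{1/2}}|w_j|\to0.\tag{6.3}$$
Fix $s<1/2$. For large $j$, the mean of $f(F_j+\nabla w_j)$ on each ball $B_s(y)\subset B_1$ is at most $C(M)$. By Proposition 5.1, the oscillation of $w_j$ on $B_{s/2}(y)$ is at most $Cs$. Since $w_j\to0$ in $L^2$ and $s$ is arbitrary, (6.3) follows.

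The sequence $\Lambda^2\nabla w_j/\varepsilon_j$ is bounded in $L^2$ and tends to zero in $L^1$. So it tends weakly to zero in $L^2$. Apply (6.1) to $\varepsilon_j\varphi$ with $\varphi\in C_c^\infty(B_1)$, expand the squares, and divide by $\varepsilon_j^2$. In the limit, $w$ minimizes $\int|\nabla w|^2+|F\diamond\nabla w|^2$.

Thus $w$ solves a strongly elliptic system with constant coefficients. Its affine Taylor polynomial $\ell$ at $0$ satisfies $|w-\ell|\le C(M)\theta^2$ on $B_{2\theta}$.

Apply (6.2) to $w_j-\varepsilon_j\ell$, with $F_j'=F_j+\varepsilon_j\nabla\ell$. By (6.3), the quartic term on the right is $o(\varepsilon_j^2)$. Hence
$$\limsup_j\varepsilon_j^{-2}\Phi(x_j,\theta r_j,F_j')\le C(M)\theta^2+\theta^{1/2}.$$
This is a contradiction if $\theta$ was chosen small enough.

**Step 3: conclusion.** In Step 2 we automatically have $|F'-F|^2\le C\theta^{-3}\Phi(x,r,F)$. Use Step 2 with $M+1$ in place of $M$, and decrease $\varepsilon$. We can then iterate at every point of $B_{r/2}(x)$, starting from radius $r/2$. Campanato's criterion gives a uniform $C^{1,\gamma}$ bound for some $\gamma>0$.

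In analytic coordinates on $S^n$, the integrand is analytic. It satisfies the strict Legendre–Hadamard condition, because $D^2f(F)[\xi,\xi]\ge2|\xi|^2$ for $\xi$ of rank one. Difference quotients, Schauder estimates and the analyticity theorem for elliptic systems [Mo, Ch. 6] finish the proof. ∎

At a common $L^2$-Lebesgue point $x$ of $\nabla u$ and $\Lambda^2\nabla u$, we have $\Phi(x,r,\nabla u(x))\to0$ as $r\to0$. For a fixed small $r$, we have $\Phi(x,r,0)\le\varepsilon$ for all large $|x|$. This proves the first assertion of Theorem C.

Since $u-N\in L^6$, the uniform derivative bounds also give
$$u-N\to0\ \text{ together with all its derivatives, as }|x|\to\infty.\tag{6.4}$$

## 7. Minimizers do not have compact support

**Proposition 7.1.** *If a minimizer equals $N$ outside a compact set, then it is constant.*

The counting argument below resembles the perimeter estimate of Alt and Caffarelli [AC].

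*Proof.* Suppose that $u$ is not constant.

**Step 1: estimates near the value $N$.** Let $\rho$ be the distance from $N$ on $S^n$, and let $0<\delta<1$. Take
$$X=\varphi(\rho)\partial_\rho,\qquad\varphi(\rho)=\varphi_0(\rho/\delta)\,\zeta(\rho).$$
Here $\varphi_0$ is smooth, bounded and nondecreasing, with $\varphi_0(t)=t$ on $[0,1]$. The smooth cutoff $\zeta\ge0$ equals $1$ on $[0,1]$ and vanishes on $[3/2,\pi]$. Since $X(u)$ has compact support, (2.1) applies.

The covariant derivative of $X$ is symmetric. Its eigenvalues $\kappa_a$ are $\varphi'$ once and $\varphi\cot\rho\ge0$ in the other directions. In an orthonormal eigenframe, the integrand of (2.1) is
$$\sum_a\kappa_a|\nabla u^a|^2+\sum_{a<b}(\kappa_a+\kappa_b)|\nabla u^a\wedge\nabla u^b|^2+m^2\varphi\sin\rho .$$

For $\rho<\delta$, all $\kappa_a\ge c/\delta$. For $\delta\le\rho\le1$, all $\kappa_a\ge0$ and $\kappa_a+\kappa_b\ge c/\rho$ when $a\neq b$. For $\rho>1$, all $\kappa_a\ge-C$. It follows that
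$$\int_{|u-N|<\delta}f(\nabla u)\le C\delta\quad\text{for all }\delta>0,\qquad\int_{u\ne N}\frac{|\Lambda^2\nabla u|^2}{|u-N|}<\infty.\tag{7.1}$$
A dyadic summation of the first bound gives
$$\int f(\nabla u)\,(1+|u-N|/r)^{-5/4}\le Cr.\tag{7.2}$$

**Step 2: a good ball.** Let $\vartheta_r(x)$ be the fraction of $B_{r/8}(x)$ on which $u=N$. For small $r$, the set $\{\vartheta_r<1/2\}$ lies in a fixed ball and has measure at least $c$. So its projection to a horizontal plane has area at least $c'$. By continuity, every vertical line meeting this set contains a point where $\vartheta_r=1/2$.

We can therefore choose exactly $\lfloor c''r^{-2}\rfloor$ disjoint balls $B_r(x_i)$ with $\vartheta_r(x_i)=1/2$. Their union has volume $O(r)$.

Put $v_i(y)=(u(x_i+ry)-N)/r$. By (7.2), and by absolute continuity of the second integral in (7.1),
$$\sum_i\int_{B_1}\frac{f(\nabla v_i)}{(1+|v_i|)^{5/4}}\le Cr^{-2},\qquad\sum_i\int_{B_1\cap\{v_i\ne0\}}\frac{|\Lambda^2\nabla v_i|^2}{|v_i|}=o(r^{-2}).$$
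So one of these maps, which we call $v_r$, with centre $x_r$, satisfies
$$\int_{B_1}\frac{f(\nabla v_r)}{(1+|v_r|)^{5/4}}\le C,\qquad\int_{B_1\cap\{v_r\neq0\}}\frac{|\Lambda^2\nabla v_r|^2}{|v_r|}\to0\quad(r\to0).\tag{7.3}$$

**Step 3: a uniform bound.** Let $H(t)=1+\operatorname{ess\,sup}_{B_t}|v_r|$, which is finite. By (7.3), $\int_{B_t}f(\nabla v_r)\le CH(t)^{5/4}$.

Let $1/8\le s<t\le1$. Apply Proposition 5.1 along a chain of at most $C/(t-s)$ balls of radius $t-s$ centred in $B_s$, starting from the zero set of $v_r$. This gives
$$H(s)\le C(t-s)^{-2}H(t)^{5/6}\le\tfrac12H(t)+C(t-s)^{-12}.$$
By the iteration lemma, $H(1/2)\le C$. Now (7.3) shows that $v_r$ is bounded in $W^{1,2}(B_{1/2})$ and that $\Lambda^2\nabla v_r\to0$ in $L^2(B_{1/2})$. Hence $\mathcal A(\nabla v_r)\to0$ in $L^1(B_{1/2})$.

**Step 4: contradiction.** After rescaling, the right side of (2.2) is $O(r)$ in $L^1(B_{1/2})$. So every subsequential limit of $v_r$ is harmonic. Each $v_r$ vanishes on half of $B_{1/8}$, so the limit vanishes on a set of positive measure, and hence identically. Thus $v_r\to0$ in $L^2(B_{1/2})$.

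Use (2.1) with $X=\eta^2\,((N\cdot y)y-N)$, where $\eta$ is a cutoff between $B_{r/4}(x_r)$ and $B_{r/2}(x_r)$. The covariant derivative of $(N\cdot y)y-N$ is $(N\cdot y)\,\mathrm{Id}$. Also $N\cdot u\ge1/2$ on $B_{r/2}(x_r)$ for small $r$. We obtain
$$\int_{B_{1/4}}f(\nabla v_r)\le C\int_{B_{1/2}}|v_r|\big(|\nabla v_r|+|\mathcal A(\nabla v_r)|\big)\to0 .$$
So $\Phi(x_r,r/4,0)\to0$. By Proposition 6.1, $v_r$ is analytic in $B_{1/8}$ for small $r$. An analytic map cannot vanish on exactly half of a ball. ∎

## 8. The far field

Let $u$ be a nonconstant minimizer, and write $r=|x|$. By (6.4), there is $L\ge1$ such that for $r\ge L$ the map $u=(\phi,\sqrt{1-|\phi|^2})$ is smooth, with $|\phi|+|\nabla\phi|\le1/4$. The second derivatives are bounded there, so (2.2) gives
$$|(\Delta-m^2)\phi|\le C(|\nabla\phi|^2+m^2|\phi|^2).\tag{8.1}$$
Let $\chi$ be a smooth radial cutoff that equals $0$ near $\overline{B_L}$ and $1$ off $B_{2L}$. Put
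$$\psi=\chi\phi,\qquad g=(-\Delta+m^2)\psi,\qquad Y(x)=\frac{e^{-m|x|}}{4\pi|x|}.$$

**Proposition 8.1.** *Let $m>0$. Then $|\psi|+|\nabla\psi|\le Ce^{-mr}/(1+r)$ and $|g|\le Ce^{-2mr}$. For $x\in\mathbb R^3$ and $\nu\in S^2$,*
$$\lim_{R\to\infty}\frac{\psi(x+R\nu)}{Y(R\nu)}=e^{-m\nu\cdot x}a(\nu),\qquad\text{where }a(\nu)=\int e^{m\nu\cdot y}g(y)\,dy.\tag{8.2}$$
*The function $a:S^2\to\mathbb R^n$ is not identically zero.*

*Proof.* By (8.1), $\Delta|\phi|^2\ge(6m/5)^2|\phi|^2$ for large $r$. The maximum principle gives $|\phi|^2\le Ce^{-6mr/5}$. Interior estimates for (8.1) give
$$|\phi(x)|+|\nabla\phi(x)|\le C\|\phi\|_{L^2(B_1(x))}.\tag{8.3}$$
So $g=O(e^{-6mr/5})$. The formula $\psi=Y*g$ now gives the bound on $\psi$. The bounds on $\nabla\psi$ and $g$ follow from (8.3) and (8.1). Dominated convergence gives (8.2).

Suppose that $a\equiv0$, and that $g=O(e^{-\kappa r})$ for some $\kappa>m$. We claim the Carleman inequality
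$$\int e^{2\tau r}r^{-2}(|\psi|^2+|\nabla\psi|^2)\le C_m\int e^{2\tau r}|g|^2\qquad(m\le\tau<\kappa),\tag{8.4}$$
with $C_m$ depending only on $m$.

It suffices to prove this for each spherical harmonic. Let $w(r)/r$ and $g_l(r)$ be corresponding coefficients of $\psi$ and $g$ in degree $l$, and put $\beta=l(l+1)$. Then
$$w''-(m^2+\beta r^{-2})w=-rg_l .$$
The homogeneous equation has solutions asymptotic to $e^{\pm mr}$. Since $a\equiv0$, we have $w=o(e^{-mr})$. Variation of constants from infinity therefore gives $w,w',w''=O(re^{-\kappa r})$.

Put $z=e^{\tau r}w$, which vanishes for $r\le1$, and $S=\partial_r^2+\tau^2-m^2-\beta r^{-2}$. Integration by parts gives
$$\int e^{2\tau r}r^2g_l^2\,dr=\int(Sz-2\tau z')^2dr\ge4\tau^2\int z'^2\,dr+4\tau\beta\int r^{-3}z^2\,dr .$$
The contribution of this mode to the left side of (8.4) is at most
$$C\int z'^2+(1+\tau^2)r^{-2}z^2+\beta r^{-3}z^2\,dr .$$
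Hardy's inequality $\int r^{-2}z^2\le4\int z'^2$ now proves (8.4).

By (8.4), (8.3) and (8.1), we may replace $\kappa$ by any number less than $2\kappa$. Repeating this shows that $\psi$, $\nabla\psi$ and $g$ decay faster than every exponential. Hence (8.4) holds for all $\tau\ge m$.

By (8.1), there is $L'\geq 2L$ such that $C_m|g|^2\le\frac12r^{-2}(|\psi|^2+|\nabla\psi|^2)$ for $r\ge L'$. Absorbing this part of the right side of (8.4) gives
$$\int_{r>L'}e^{2\tau r}r^{-2}|\psi|^2\le Ce^{2\tau L'} .$$
Letting $\tau\to\infty$, we find that $\psi=0$ for $r>L'$. This contradicts Proposition 7.1. ∎

The next statement was proved in [MSS] for Skyrme fields satisfying their regularity assumptions.

**Proposition 8.2.** *Let $m=0$. There are an integer $k\ge2$, a number $\epsilon>0$, and a nonzero harmonic map $h:\mathbb R^3\setminus\{0\}\to\mathbb R^n$, homogeneous of degree $-k$, such that*
$$|\phi-h|+r|\nabla(\phi-h)|=O(r^{-k-\epsilon}).$$

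*Proof.* By (8.1), $|\phi|^2$ is subharmonic for large $r$. Hence $\phi=O(r^{-1/2})$.

We next show that $\nabla\phi=O(r^{-3/2})$. On a distant ball $B=B_{|x|/2}(x)$, let $\eta=\sup_B|\phi|$. Let $y$ maximize $\operatorname{dist}(y,\partial B)|\nabla\phi(y)|$, and put $D=\operatorname{dist}(y,\partial B)$ and $G=|\nabla\phi(y)|$. For $s\le D/2$ we have $|\nabla\phi|\le2G$ on $B_s(y)$, so the gradient estimate for Poisson's equation gives $G\le C_0(\eta/s+sG^2)$. When $\eta$ is small, this fails for $s=2C_0\eta/G$. Therefore $DG\le4C_0\eta$, which is the desired bound.

We use the standard expansion of the Newton potential. If $\psi\to0$ and $\Delta\psi=O(r^{-2-\kappa})$, with $\kappa>0$ not an integer, then
$$\psi=\sum_{1\le k<\kappa}h_k+O(r^{-\kappa}).$$
Each $h_k$ is harmonic and homogeneous of degree $-k$, and the gradient of the remainder is $O(r^{-\kappa-1})$.

We may start with any $\kappa<1$. As long as all the $h_k$ vanish, (8.1) lets us replace $\kappa$ by any noninteger below $2\kappa$. So either there is a first nonzero term $h=h_k$, or $\phi$ and $\nabla\phi$ decay faster than every power.

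In the second case, the Kelvin transform $\phi^*(y)=|y|^{-1}\phi(y/|y|^2)$ vanishes to infinite order at $0$. By (8.1) it satisfies $|\Delta\phi^*|\le C(|\phi^*|+|\nabla\phi^*|)$. Aronszajn's theorem [Ar], which covers vector-valued solutions of this inequality, gives $\phi^*=0$ near $0$. This contradicts Proposition 7.1.

It remains to exclude $k=1$. Use (2.1) with $X=\zeta(x/R)\,Ty$. Here $\zeta\in C_c^\infty$ equals $1$ near $0$, and $T$ generates the rotation of the $(e_a,N)$-plane. By rotational invariance of $f$, only the term containing $\nabla\zeta$ remains. Letting $R\to\infty$ gives $\int\nabla h_1^a\cdot\nabla\zeta=0$. Since $h_1^a$ is a multiple of $1/r$, it vanishes. ∎

This completes the proof of Theorem C.

## 9. Attraction and existence

Let $u_1,u_2$ be nonconstant minimizers, with $\phi_i,\psi_i,g_i$ as in §8 and a common $L$. Suppose that $|\phi_i|+|\nabla\phi_i|\le C\omega(r)$. Here $\omega(r)=e^{-mr}$ if $m>0$, and $\omega(r)=(1+r)^{-k}$ with $k\ge2$ if $m=0$.

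Fix a unit vector $\nu$ and let $z=R\nu$ with $R$ large. A superscript $z$ denotes translation, as in $\phi_2^z=\phi_2(\cdot-z)$. Define $u_R=u_1$ on $B_L$ and $u_R=u_2^z$ on $B_L(z)$. Elsewhere let $u_R$ be the map into the upper hemisphere whose first $n$ components are $\chi^z\phi_1+\chi\phi_2^z$.

The points $0$ and $z$ form a system of centres as $R\to\infty$. By Lemma 4.2,
$$Q(u_R)=Q(u_1)+Q(u_2)\qquad\text{for large }R.$$

Let $H=\{x\cdot\nu<R/2\}$.

**Lemma 9.1.** *We have*
$$E(u_R)=E(u_1)+E(u_2)+2W+\mathrm{err},\qquad W=\int_{\partial H}\phi_2^z\cdot\partial_\nu\phi_1-\phi_1\cdot\partial_\nu\phi_2^z .$$
*Here $\mathrm{err}=O(e^{-3mR/2})$ if $m>0$, and $\mathrm{err}=O(R^{-2k})$ if $m=0$.*

*Proof.* In the hemisphere chart, the energy density is a smooth even function $\mathcal L$ of $J=(\phi,\nabla\phi)$. Its quadratic part is $|\nabla\phi|^2+m^2|\phi|^2$. Since $|D^3\mathcal L(J)|\le C|J|$, Taylor's formula gives
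$$|\mathcal L(J+K)-\mathcal L(J)-D\mathcal L(J)K-\mathcal L(K)|\le C|J|(|J|+|K|)|K|^2 .$$
Apply this on $H\setminus B_L$, with $J$ the jet of $\phi_1$ and $K$ the jet of $\chi\phi_2^z$. On $H$ we have $\omega(|x-z|)\le\omega(|x|)$, so the remainder is $O(\omega(|x|)^2\omega(|x-z|)^2)$.

Since $\phi_1$ solves the Euler–Lagrange equation, the term $D\mathcal L(J)K$ integrates to the boundary term
$$2\int_{\partial H}\phi_2^z\cdot\partial_\nu\phi_1+O\Big(\int_{\partial H}\omega(|x|)^4\Big).$$
The term $\mathcal L(K)$ integrates to the energy of $u_2^z$ in $H$, up to $O(\omega(R-2L)^2)$.

Add the symmetric calculation on the other half-space. This gives the formula, with
$$|\mathrm{err}|\le C\int_H\omega(|x|)^2\omega(|x-z|)^2+C\int_{\partial H}\omega(|x|)^4+C\omega(R-2L)^2 .$$
For $m>0$, use $|x|+|x-z|\ge R$. For $m=0$, use $k\ge2$ and $|x-z|\ge R/2$ on $H$. ∎

### Proof of Theorem A

By Green's identity,
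$$W=-\int_H\psi_2^z\cdot g_1+\int_H\psi_1\cdot g_2^z .$$
By Proposition 8.1, the second integral is $O(R^2e^{-3mR/2})$. On $H$ we have $|\psi_2^z(x)|\le Ce^{m|x|}Y(z)$. So (8.2) and dominated convergence give
$$E(u_R)=E(u_1)+E(u_2)-\frac{e^{-mR}}{2\pi R}\big(a_1(\nu)\cdot a_2(-\nu)+o(1)\big).$$

Rotations of space, and rotations in $SO(n)$ of the target fixing $N$, preserve both energy and charge. Since $a_1,a_2\not\equiv0$, we can rotate each map in space so that $a_1(\nu)\neq0$ and $a_2(-\nu)\ne0$. We can then rotate $u_2$ in the target so that $a_1(\nu)\cdot a_2(-\nu)>0$. Hence
$$I_{p+q}<I_p+I_q\quad\text{whenever }p,q\ne0\text{ and }I_p,I_q\text{ are attained.}\tag{9.1}$$

If $J\ge2$ in Proposition 4.3, then (4.2) and (9.1) give
$$I_q\le I_{q_1+q_2}+\sum_{j\ge3}I_{q_j}<\sum_jI_{q_j}=I_q ,$$
which is impossible. So $J=1$, and $I_q$ is attained. The constant map attains $I_0$. Therefore (9.1) holds for all $p,q\neq0$.

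This argument applies to any minimizing sequence. Its unique charged profile has energy $I_q$. After translation, $(m(u_k-N),\nabla u_k,\Lambda^2\nabla u_k)$ thus converges weakly in $L^2$ with convergent norms, and hence strongly. ∎

### Proof of Theorem B

**Two copies of a minimizer attract.** Let $u_1$ be a minimizer of charge $q\ne0$, with leading term $h$ of degree $-k$. Then $h(-x)=(-1)^{k-1}h(x)$. Put $c_a=\int_{x\cdot\nu>1/2}|\nabla h^a|^2$; these numbers are not all zero.

Choose $D=\operatorname{diag}(\epsilon_1,\dots,\epsilon_n)$, with $\epsilon_a=\pm1$, such that
$$S=(-1)^{k-1}D\in SO(n),\qquad\sum_a\epsilon_ac_a>0 .$$
The identity works unless $n=3$ and $k$ is even. In that case, put a single minus sign at the smallest $c_a$.

Let $O$ be the rotation by $\pi$ about $\nu$, and let $u_2(x)=Su_1(Ox)$, with $S$ fixing $N$. Let $x^*$ be the mirror image of $x$ in $\partial H$. Then $O(x-z)=-x^*$, so the leading term of $\phi_2^z$ is $D\,h(x^*)$. Therefore
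$$W=2\sum_a\epsilon_a\int_{\partial H}h^a\partial_\nu h^a+o(R^{1-2k})=-2R^{1-2k}\Big(\sum_a\epsilon_ac_a+o(1)\Big).$$
By Lemma 9.1, $I_{2q}<2I_q$ whenever $q\neq0$ and $I_q$ is attained.

It follows that the $q_j$ in Proposition 4.3 are pairwise distinct. A finite set of integers has only finitely many subset sums, so infinitely many $I_q$ are attained. For any $q\ne0$ we also obtain
$$I_{2q}\le\sum I_{2q_j}<2\sum I_{q_j}=2I_q .$$

**Charge two.** A spatial reflection shows that $I_{-q}=I_q$, and that one is attained if the other is. Suppose that $I_2$ is not attained. The $q_j$ in its decomposition are distinct, so some of them are negative. Let the negative ones sum to $-p\le-1$. The positive ones then sum to $p+2$. We show that this contradicts $I_2\le2I_1$.

Inverse stereographic projection $\mathbb R^3\to S^3$ has conformal factor $\varrho=2/(1+r^2)$, with $\int\varrho^2=4\pi^2$ and $\int\varrho^4=2\pi^2$.

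For $n=3$, the best dilation of this map gives $I_1\le12\sqrt2\,\pi^2$. The pointwise bound in §2 gives $I_q\ge12\pi^2|q|$. Hence $I_2\ge48\pi^2>2I_1$, a contradiction.

For $n=2$, composing with the Hopf map gives
$$I_1\le\int8\varrho^2+16\varrho^4=64\pi^2 .$$
We need the Vakulenko–Kapitanski bound [VK] with a sufficiently good constant:
$$I_q\ge31\pi^2|q|^{3/4}.\tag{9.2}$$

To prove (9.2), let $\widehat{\mathbf B}(\xi)=\int e^{-ix\cdot\xi}\mathbf B\,dx$. Let $b_\pm(\xi)$ be its components along the eigenvectors $(e_1\pm ie_2)/\sqrt2$ of curl, where $e_1,e_2\perp\xi$ are orthonormal. Then
$$16\pi^2Q=(2\pi)^{-3}\int\frac{|b_+|^2-|b_-|^2}{|\xi|}\,d\xi .$$
Since $\mathbf B$ is real, $|b_\pm|^2\le\frac12\|\mathbf B\|_1^2$. By Plancherel's theorem, $(2\pi)^{-3}\int|b_\pm|^2\le\|\mathbf B\|_2^2$.

Under these constraints, $\int|b_\pm|^2/|\xi|$ is largest when $|b_\pm|^2$ equals its upper bound on a ball about the origin and vanishes elsewhere. The radius $\kappa$ of this ball satisfies $\kappa^3=12\pi^2\|\mathbf B\|_2^2/\|\mathbf B\|_1^2$. Thus
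$$16\pi^2|Q|\le\frac{3\|\mathbf B\|_2^2}{2\kappa}=\tfrac32(12\pi^2)^{-1/3}\big(\|\mathbf B\|_1\|\mathbf B\|_2^2\big)^{2/3}.$$
From $E\ge2\|\mathbf B\|_1+\|\mathbf B\|_2^2$ we get $\|\mathbf B\|_1\|\mathbf B\|_2^2\le E^2/8$. Hence $E^4\ge(2^{23}/9)\pi^8|Q|^3$. Since $2^{23}/9>31^4$, this proves (9.2).

Now use (9.2) and the subadditivity of $t^{3/4}$. If $p=1$, then
$$I_2\ge I_1+31\cdot3^{3/4}\pi^2>I_1+70\pi^2>2I_1 .$$
If $p\ge2$, then
$$I_2\ge31(2^{3/4}+4^{3/4})\pi^2>139\pi^2>2I_1 .$$
Both cases are impossible, so $I_2$ is attained. ∎

**Remark.** For $m>0$ all tails decay at the same rate, so their linear interaction always dominates. For $m=0$ and very different multipole orders, the response of one soliton's core to the other's tail may be larger than the linear interaction. This is the restriction met in [MSS], and it is why our method does not give every charge in the massless case.
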